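\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\bx}{\bar{x}}
\newcommand{\br}[1]{\langle #1\rangle}
\newcommand{\sgn}{\operatorname{sign}}

\begin{document}
\title{Every knot is a choreography of the $n$-body problem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that every tame knot type is the path of a simple choreography of the Newtonian $n$-body problem, with equal masses and in an inertial frame, for all sufficiently large $n$. Every tame link type is realized in the same way by a multiple choreography. The solutions are built from the Lagrange triangle by adding larger and faster rotating polygons, one at a time. Their paths are spliced together at near collisions in which two bodies trade places. The proof does not use a computer.
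\end{abstract}

\section{Introduction}

In a \emph{simple choreography}, $n$ equal masses move under Newton's law along one closed curve, at equal time lags. The rotating regular polygon is the classical example. The figure eight was found numerically by Moore \cite{Mo} and established by Chenciner and Montgomery \cite{CM}, and Sim\'o \cite{Si} computed many others.

Many existence proofs minimize the action in a symmetry class \cite{BT,FT,Yu}. This gives little control of the knot type of a spatial choreography, because the curve can pass through itself without any two bodies colliding.

The known knotted examples come from rotating frames. Arioli, Barutello and Terracini \cite{ABT} studied a mountain pass branch for three bodies. Chenciner and F\'ejoz \cite{CF} found spatial choreographies along the vertical families of the polygon, and Calleja, Doedel and Garc\'{\i}a-Azpeitia \cite{CDG} found torus knots numerically on secondary branches. The work closest to ours is that of Calleja, Garc\'{\i}a-Azpeitia, Lessard and Mireles James \cite{CGLM}. With computer assistance, they prove the existence of countably many torus knot choreographies for $n=4,5,7$, among them a trefoil for five bodies. For large $n$, Buck \cite{Bu} showed that very general closed curves carry \emph{approximate} solutions. The force between neighbours diverges logarithmically in that limit, and the continuum theory of \cite{CPS} is restricted to potentials weaker than Newton's.

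\textbf{Contribution:} \emph{For every tame knot type $\mathcal K$ there is an $n_0$ such that, for every $n\ge n_0$, the Newtonian problem of $n$ equal masses has a collision-free simple choreography whose path in the inertial frame is an embedded curve of type $\mathcal K$. The analogous statement holds for links.}

The precise statement is Theorem~\ref{thm:main}. The proof makes use of the logarithmic divergence. A regular $N$-gon of unit masses that advances by one vertex per unit time has speed about $(\log N)^{1/3}$. Seen from a fixed periodic solution, a very large polygon is therefore a straight line along which one fast body passes per unit time, and this is a small perturbation. If the fast body meets a slow one almost head on, the two trade places and their paths are spliced. Theorem~\ref{thm:add} adds a polygon in this way and preserves nondegeneracy, so it can be iterated. We arrange the polygons so that the result is a diagram with a single multiple crossing. By Adams et al.\ \cite{Ad}, every link has such a diagram.

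Orbits that shadow collisions go back to Poincar\'e's solutions of the second species; see \cite{BM,BN}. A different way of inserting one solution into another, by cabling, is developed in \cite{FG}. As in \cite{CGLM}, we handle the symmetries with unfolding parameters that vanish because of the conservation laws.

Our $n_0$ is enormous and we do not estimate it, so the small values of $n$ in \cite{CGLM} are not covered. We do not know whether some fixed number of bodies realizes all knots.

Section~\ref{sec:form} states the theorem on adding a polygon and sets up its equations. Section~\ref{sec:fix} solves them, using estimates proved in Section~\ref{sec:est}. Section~\ref{sec:res} builds the knots.

\section{Formulation of the problem}\label{sec:form}

\subsection{Choreographies}

With unit masses and $K(\xi)=\xi/|\xi|^3$, Newton's equations in $\R^3$ are
\[
\ddot q_i=\sum_{j\ne i}K(q_j-q_i).
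\]
A collision-free solution is \emph{cyclic} if $q_i(t+1)=q_{\pi(i)}(t)$ for some permutation $\pi$. Its \emph{trace} consists of one oriented closed curve for each cycle of $\pi$. It is a simple choreography when $\pi$ has only one cycle. The trace \emph{is a link} if its curves are regular, simple and disjoint.

Let $\cM$ be the orbit of a cyclic solution under rigid motions and time shifts. The solution is \emph{nondegenerate} if every solution of the linearized equations with the same periodicity is tangent to $\cM$.

Let $e,m,\nu=e\times m$ be an orthonormal frame. The regular $N$-gon, which we call a \emph{ring}, is the cyclic solution $Y_j=Y(\cdot+j)$, $j\in\Z/N\Z$, where
\[
Y(t)=R\sin\tfrac{2\pi t}{N}\,e+R\bigl(1-\cos\tfrac{2\pi t}{N}\bigr)m .
\]
Its speed $v=2\pi R/N$ is determined by
\begin{equation}\label{eq:v}
v^3=\frac{\pi}{2N}\sum_{j=1}^{N-1}\frac1{\sin(\pi j/N)}=\log N+O(1).
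\end{equation}
We represent $j$, and $t$ modulo $N$, by numbers of modulus at most $N/2$, and write $\br t=1+|t|$. Constants $c,C>0$ do not depend on $N$.

\subsection{Symmetries and admissible lines}

Let $x=(x_1,\dots,x_k)$ be a cyclic solution, with orbit $\cM$ and centre of mass $\mu(x)$. Let $\perp$ denote the projection orthogonal to the axis $\R e$. Fix a set $E$ of at most two indices, the \emph{exchanges}, and consider
\[
W(\bx)=\sum_{i\notin E}\log|\bx_i(0)^\perp|,\qquad \bx\in\cM,
\]
subject to the constraints $\bx_a(0)^\perp=0$ for $a\in E$. This problem is invariant under rotations about the axis and translations along it. The axis is \emph{admissible for $x$ at time $0$} if:
\begin{itemize}
\item $x$ is a constrained critical point of $W$, nondegenerate modulo these two symmetries;
\item $\mu(x)^\perp\ne0$;
\item the multipliers $\lambda_a\perp e$, defined by $dW+\sum_a\lambda_a\cdot d\bx_a(0)=0$, satisfy $\det(e,\lambda_a,\dot x_a(0))\neq0$.
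\end{itemize}
Admissibility of any other line and time is defined by a rigid motion and a time shift. It does not depend on the orientation of the line.

Two oriented strands that pass close to each other form a two-string braid with one half twist. To \emph{double} this crossing is to replace the half twist by a full twist of the same sign.

\begin{theorem}[Adding a ring]\label{thm:add}
Let $x$ be a nondegenerate cyclic solution for which $\R e$ is admissible at time $0$, and let $m=\pm\mu(x)^\perp/|\mu(x)^\perp|$, with either sign. For every large $N$ there is a nondegenerate cyclic solution of $k+N$ bodies, with positions $x_i^N$ and $y_j=y(\cdot+j)$. Here $x^N$ has the periodicity of $x$, the curve $y$ is $N$-periodic, and for each $a\in E$ two bodies swap the labels $x_a^N$ and $y_0$ at a time $t_a=O(1/v)$. As $N\to\infty$:
\begin{enumerate}
\item[(i)] $x^N\to x$ uniformly, and in $C^2$ on compact sets of noninteger times.
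\item[(ii)] Outside windows of length $O(1/v)$ around the $t_a$ we have $y=Y+u$, where $u=o(1)\br t^{1/2}$ and $\dot u=o(1)$ uniformly. Moreover $\ddot u=o(1)$ outside any fixed neighbourhood of $0$, and $\ddot u=o(v/N)$ for $|t|\ge N/8$.
\item[(iii)] Suppose the trace of $x$ is a link that meets the axis only at the points $x_a(0)$, $a\in E$. Then the new trace is a link. It is obtained by adding the circle $Y$, pushed slightly off each $x_a(0)$ in the direction $\lambda_a$, and doubling the crossings at these points.
\end{enumerate}
\end{theorem}

\subsection{The Kepler problem at an exchange}

We work with complex parameters, so that Cauchy's estimates control all derivatives. Every argument of $K$ will be relatively close to a real vector, and $|\xi|$ in $K$ then means the principal root of $\xi\cdot\xi$.

Let $w,p\in\C^3$ satisfy $w\cdot p=0$, with $w/v$ and $vp$ within $O(\delta)$ of fixed nonzero orthogonal real vectors. Here $\delta$ is small and independent of $N$. Put $V^2=w\cdot w+p\cdot p$, $\varkappa=V/\sqrt{w\cdot w}$ and $\tau=2/V^3$. The hyperbola
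\begin{equation}\label{eq:kep}
\xi=\tau\varkappa\bigl[(\cosh H-\varkappa)w+\sinh H\,p\bigr],\qquad t=\tau(\varkappa\sinh H-H)
\end{equation}
solves $\ddot\xi=-2K(\xi)$. Set $\omega(t)=\sgn(t)\xi(t)-wt$.

\begin{lemma}\label{lem:kep}
For real $t$, the vector $\xi(t)$ is holomorphic in $(w,p)$, lies within $C\delta|\xi|$ of a real vector, and satisfies
\[
|\xi|^3\ge(\tfrac92-C\delta)t^2,\qquad |\xi|\ge cv|t| .
\]
The $w$-component of $\omega$ is odd, its $p$-component is even, and for $t>0$
\begin{equation}\label{eq:om}
\omega=\tau\bigl(H+\varkappa\exp(-H)-\varkappa^2\bigr)w+(t+\tau H)p .
\end{equation}
In particular $\omega=O(v^{-2}\log v)$ for $|t|\le C/v$, and $\dot H=O(v)$, $\dot\omega=O(1/v)$ for $|t|\asymp1/v$.
\end{lemma}

\begin{proof}
Take real data and $H>0$, and put $b=\varkappa-1$ and $g=\varkappa(\cosh H-1)$. Then $|\xi|=\tau V(b+g)$, $t\le\tau H(b+g/3)$ and $H^2\le2g$. The inequality of arithmetic and geometric means gives $2g(b+g/3)^2\le\frac49(b+g)^3$. Hence $|\xi|^3\ge\frac92t^2$. Also $|\xi|\ge Vt$, because $\exp(-H)+H\ge1$.

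Complex data change $\tau$ and $b$ by factors $1+O(\delta)$. Apply Rouch\'e's theorem to $t=\tau b\sinh H+\tau(\sinh H-H)$. It shows that $H$ changes holomorphically by $O(\delta)\min(1,|H|)$, so $\xi$ changes by $O(\delta)|\xi|$. The remaining claims follow from \eqref{eq:kep}.
\end{proof}

\subsection{The equations for the corrections}

Put $d_a=x_a(0)\cdot e$. Fix a small $\rho>0$ such that the intervals $[d_a-2\rho,d_a+2\rho]$ are disjoint. Let $\chi$ be a smooth even cutoff, equal to $1$ on $[-\rho/2,\rho/2]$ and supported in $(-\rho,\rho)$.

The \emph{parameters} are $\bx$ in the complexification of $\cM$, with $\mu(\bx)\cdot e=\mu(x)\cdot e$, together with $\theta_a\in\C$ and complex vectors $\lambda_a'\perp e$. They range over a ball of radius $\delta\ll\rho$ about $(x,0,\lambda_a)$. Time runs along the path
\[
\Gamma:\quad t=s+\frac1v\sum_a\theta_a\,\chi\Bigl(\frac{vs-d_a}2\Bigr),\qquad |s|\le\tfrac12 .
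\]
On the \emph{window} $|vs-d_a|\le\rho$ the local time $t'=t-t_a$ is real, where $t_a=(d_a+\theta_a)/v$. Dots denote derivatives in $t$.

The \emph{unknowns} are $C^1$ functions $\phi_i,u_j$ of $s$. They satisfy $\phi_i(\frac12)=\phi_{\pi(i)}(-\frac12)$ and $u_j(\frac12)=u_{j+1}(-\frac12)$, and so do their derivatives. Put $\tilde x=\bx+\phi$, $\tilde y=Y+u$ and
\[
D_a=(\tilde y_0-\tilde x_a)(t_a),\qquad w_a=(\dot{\tilde y}_0-\dot{\tilde x}_a)(t_a).
\]
Let $p_a$ be the projection of $2\lambda_a'/v$ orthogonal to $w_a$, and let $\omega_a=\chi(vt')\omega(t')$, with data $(w_a,p_a)$. Dropping the superscript $N$, the positions are
\[
x_a=\tilde x_a-\tfrac12\omega_a\quad(a\in E),\qquad y_0=\tilde y_0+\tfrac12\textstyle\sum_a\omega_a,
\]
and $x_i=\tilde x_i$, $y_j=\tilde y_j$ otherwise. Define
\[
k_i=K(y_0-x_i)\quad(i\notin E),\qquad k_a=K(y_0-x_a-D_a)+\tfrac12\ddot\omega_a\quad(a\in E),
\]
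with $\ddot\omega_a$ taken pointwise. We consider the system
\begin{equation}\label{eq:sys}
\begin{aligned}
\ddot{\tilde x}_i&=\sum_{i'\ne i}K(x_{i'}-x_i)+\sum_{j\ne0}K(y_j-x_i)+k_i,\\
\ddot{\tilde y}_j&=\sum_{j'\ne j}K(y_{j'}-y_j)-\sum_iK(y_j-x_i)\qquad(j\neq0),\\
\ddot{\tilde y}_0&=\sum_{j\ne0}K(y_j-y_0)-\sum_ik_i .
\end{aligned}
\end{equation}
Suppose that everything is real and all $D_a$ vanish. Then $x_a$ and $y_0$ swap their positions and velocities at $t_a$, and \eqref{eq:sys} is Newton's system for a cyclic solution.

Let $\cL_{\bx}$ and $\cL$ be the linearized Newton operators of $\bx$ alone and of $Y$ alone. We write \eqref{eq:sys} as
\[
\cL_{\bx}\phi=g,\qquad \cL u=f,
\]
where $g$ and $f$ collect all the remaining terms.

\section{The fixed point argument}\label{sec:fix}

We use the theorem of Earle and Hamilton \cite{EH,Ha} in the following form. \emph{A holomorphic map from the open unit ball of a complex Banach space into a smaller concentric ball is a strict contraction for the infinitesimal Carath\'eodory metric, and has a unique fixed point.} The derivative at the fixed point then has spectral radius less than $1$, so the fixed point is holomorphic in any holomorphic parameters.

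\subsection{The linear problems and the unfolding parameters}

Fix a smooth $\beta\ge0$, supported in $(\frac13,\frac12)$, with integral $1$. Since $x$ is nondegenerate and $\cL_{\bx}$ is symmetric, the problem
\[
\cL_{\bx}\phi=g+\beta\zeta_*,\qquad \zeta_*\in T_{\bx}\cM,\qquad \int\beta\,\phi\cdot\zeta\,dt=0\quad(\zeta\in T_{\bx}\cM)
\]
has a unique solution $\phi=\cG_{\bx}g$. Variation of constants gives $\|\phi\|_{C^1}\le C\|g\|_{L^1}$, and holomorphic dependence on the parameters.

For the ring, write $z_j=u_j\cdot\nu$ and $\Delta_du_j=u_{j+d}-u_j$, and set
\[
[u]=\sup_\Gamma\bigl(\|\Delta_1u\|_{\ell^2}+|\partial_su_0|\bigr),\qquad
[u]_\nu=\sup_\Gamma\bigl(\|z\|_{\ell^2}+\|\br j\Delta_1z_j\|_{\ell^2}\bigr).
\]
We represent forces as
\begin{equation}\label{eq:f}
f_j=S_j-S_{j-1}+h\,\delta_{j0}
\end{equation}
and call $S$ the \emph{stress}. Put $S_j^\sharp=\br jS_j\cdot\nu$, $\|S\|_p=\int\|S\|_{\ell^p}\,ds$ and $\|h\|_1=\int|h|\,ds$. The unfolding force for the ring is $\beta r$, where
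\[
r_j=b\,\delta_{j0}+b'\nu(\delta_{j0}-\delta_{j1})+\frac{\Lambda\times(Y_j-Rm)}{NR^2},\qquad b\in\C^3,\quad b'\in\C,\quad\Lambda\perp m .
\]

\begin{proposition}\label{prop:lin}
The kernel of $\cL$ consists of the infinitesimal rigid motions. For each $f$ there is a unique $r$ such that $\cL u=f+\beta r$ is solvable. A solution $u=\cG f$ can be chosen linear in $f$ and holomorphic in $\theta$, with $u_0(\frac12)\parallel\nu$ and
\begin{align*}
[u]&\le C\bigl(\|h\|_1+\|S\|_2+N^{-1/5}\|S\|_1+\|S^\sharp\|_2\bigr),\\
[u]_\nu&\le C\bigl(\|h\|_1+v^3\|S^\sharp\|_2\bigr),\\
\Lambda\cdot e&=-2\sum_j\int_\Gamma(Y_j\cdot m)(f_j\cdot\nu)\,dt+O\Bigl(\frac vN\bigl(\|h\|_1+\|S^\sharp\|_2\bigr)\Bigr).
\end{align*}
\end{proposition}

Let $\mathcal D$ be the set of unknowns with $u_0(\frac12)\parallel\nu$ and
\[
\|\phi\|_{C^1},\ [u]<v^{-2/3},\qquad [u]_\nu<v^{1/3},\qquad \|\ddot\phi_a\|_\infty,\ \|\ddot u_0\|_\infty<v^{1/3}\ \text{ on window }a .
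\]
This is the unit ball of a Banach space. On $\mathcal D$ we have $|z_j|^2\le[u]_\nu^2/N+2[u][u]_\nu=o(1)$, and hence $u_0=o(1)$.

\begin{proposition}\label{prop:force}
Let $\delta$ be small. The force $f$ has a representation \eqref{eq:f} such that, uniformly on $\mathcal D$ and in the parameters,
\[
\|g\|_{L^1}+\|h\|_1\le C\frac{\log v}v,\quad \sup_\Gamma\|S\|_{\ell^2}\le\frac C{v^2},\quad\|S\|_1\le Cv,\quad\|S^\sharp\|_2\le\frac C{v^3},
\]
and $|g_a|,|h|\le\frac12v^{1/3}$ on window $a$. Moreover, for bounded $\zeta\in T_{\bx}\cM$,
\begin{align}
\int_\Gamma g\cdot\zeta\,dt&=-\frac2v\Bigl(dW(\zeta)+\sum_a\lambda_a'\cdot\zeta_a(0)+o(1)\Bigr),\label{eq:kick}\\
\sum_j\int_\Gamma(Y_j\cdot m)(f_j\cdot\nu)\,dt&=\frac{2\pi v}N\bigl(k\,\mu(\bx)\cdot\nu+o(1)\bigr).\label{eq:pend}
\end{align}
\end{proposition}

Formula \eqref{eq:pend} says that the old system hangs from the line like a pendulum in the field of the ring. This torque is exponentially small in $v$, and it is what fixes the plane of the ring.

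\subsection{Proof of Theorem \ref{thm:add}}

\emph{Reduction.} By the two propositions, the holomorphic map $(\phi,u)\mapsto(\cG_{\bx}g,\cG f)$ sends $\mathcal D$ into $\frac23\mathcal D$ for large $N$. Here the second derivatives on the windows are read from the equations. So there is a fixed point, holomorphic in the parameters.

Take as coordinates on $\cM$ the rotation angle about the axis, the translation along it, and coordinates $\sigma$ on a transverse slice. We impose
\begin{equation}\label{eq:red}
v\int_\Gamma g\cdot\partial_\sigma\bx\,dt=0,\qquad D_a=0,\qquad\frac Nv\,\Lambda\cdot e=0 .
\end{equation}
Up to constant factors, the left sides converge uniformly to
\[
\partial_\sigma\Bigl(W+\sum_a\lambda_a'\cdot\bx_a(0)\Bigr),\qquad(d_a+\theta_a)e-\bx_a(0),\qquad\mu(\bx)\cdot\nu .
\]
By admissibility, the first two vanish nondegenerately along the curve of rotations of $(x,0,\lambda_a)$. The third has a simple zero on that curve, since $\mu(x)\cdot m\neq0$. By Cauchy's estimates, \eqref{eq:red} has a locally unique, nondegenerate solution tending to $(x,0,\lambda_a)$. This solution and its fixed point are real, by uniqueness.

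\emph{The unfolding parameters vanish.} We now have a cyclic motion that satisfies Newton's equations with extra forces $\beta\zeta_*$ and $\beta r$, where $\Lambda\parallel\nu$. Let $M_1$ and $M_2$ be the pairings of $\beta\zeta_*$ with the axial rotation and the axial translation of $\bx$, and let $M=|M_1|+|M_2|$. By \eqref{eq:red}, $|\zeta_*|\le CM$.

Momentum, angular momentum and energy are $1$-periodic. So the extra forces have zero total impulse, torque and work. The impulse gives $|b|\le CM$ and $b\cdot e=-M_2$. On the support of $\beta$,
\[
\sum_jy_j\times r_j=y_0\times b+b'(vm+o(1))+\Lambda+O(N^{-1/2}|\Lambda|).
\]
The transverse components of the torque give $|b'|\le CM$ and $|\Lambda|\le CvM$. Since $y_0^\perp=o(1)$, the axial component gives $M_1=o(M)$. The work gives $vM_2=O(M)$. Thus $M=0$, and all the extra forces vanish.

Assertions (i) and (ii) now follow from the definition of $\mathcal D$ and the equations. The one exception is the last bound in (ii), which is proved in Section~\ref{sec:far}.

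\emph{Nondegeneracy.} Let $q$ be the new solution and $\zeta$ a periodic solution of its linearized equations. The path $q+\epsilon\zeta$ determines parameters and unknowns, smoothly in $\epsilon$. Indeed, $t_a$ is the time of closest approach, $(w_a,p_a)$ describes the osculating hyperbola, and $\bx$ is fixed by the orthogonality condition on $\phi$. With these choices $D_a=0$.

Seven conditions remain: that $\mu(\bx)\cdot e$ has its prescribed value, and that the rigid motion $u-\cG\cL u$ vanishes. Suppose they hold to first order in $\epsilon$. Then so do the fixed point equation and \eqref{eq:red}. Both are nondegenerate, so $\zeta=0$. The space of all $\zeta$ therefore has dimension at most seven. The orbit of $q$ has dimension seven, because $q$ is neither collinear nor a rigid rotation.

\emph{The trace.} Away from the points $x_a(0)$, assertion (iii) follows from the $C^1$ smallness of $\phi$ and $u$. Near $x_a(0)$, use the component along $w_a\times p_a$ as a height. The correction $\omega_a$ does not affect it. By the determinant condition, both bodies change height at the same nonzero rate on the window, up to $o(1)$. Their paths thus form a two-string braid.

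Where $\chi=1$, their relative position is $\xi(t')+O(v^{1/3}t'^2)$. They reach equal heights at times $t'$ and $t'(1+o(1))$. Lemma~\ref{lem:kep} and the Kepler energy give $|t'\dot\xi|\le C|\xi|$. So the difference of the two points at equal height is $\xi+o(|\xi|)$. It is nonzero, and by \eqref{eq:kep} it turns through $-2\pi+o(1)$ in the oriented plane $(w_a,p_a)$. For the line pushed in the direction $\lambda_a$, the corresponding vector is $w_at'+\epsilon p_a$, which turns through $-\pi$. This proves (iii). \qed

\section{The technical estimates}\label{sec:est}

\subsection{Fourier estimates for the ring}

In this subsection time is real, and $u(t+j)=u_j(t)$ is a function on $\R/N\Z$. Let $\Pi$ project on the Fourier modes $|l|\le2\sqrt N$. With $L^p$ norms on $\R/N\Z$, put
\begin{equation}\label{eq:star}
\|\sigma\|_*=\|\sigma\|_2+v^3\|\Pi\sigma\|_2\le C\min\bigl(v^3\|\sigma\|_2,\ \|\sigma\|_2+N^{-1/5}\|\sigma\|_1\bigr).
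\end{equation}
The weight $\varrho(t)=\frac N{2\pi}(\exp(-2\pi it/N)-1)$ satisfies $|\varrho|\asymp|t|$.

\begin{lemma}\label{lem:four}
The ring is nondegenerate for every $N\ge3$. If $\int\dot Y\times\sigma=0$, then $\cL u=\dot\sigma$ has a solution, linear in $\dot\sigma$, such that
\[
\|\dot u\|_2\le C\|\sigma\|_*,\quad\|\dot z\|_2\le C\|\sigma\cdot\nu\|_*,\quad\|z\|_2+\|\varrho\dot z\|_2\le C\|\varrho\,\sigma\cdot\nu\|_* .
\]
\end{lemma}

\begin{proof}
We may take $\sigma$ real. Let $u^{(l)}$ be the $l$-th Fourier component of $u$. Then
\[
Q(u):=-\int u\cdot\cL u=\sum_{l\neq0}a_l\|\dot u^{(l)}\|_2^2+Q'(u),\qquad
Q'(u)=\frac32\sum_{d=1}^{N-1}\int\frac{(\Delta_du\cdot\Delta_dY)^2}{|\Delta_dY|^5}.
\]
Here, with $\varphi_d=\pi d/N$ and $J_l(\varphi)=\sin(l\varphi)/(l\sin\varphi)$,
\[
a_l=\frac{\pi}{2Nv^3}\sum_{d=1}^{N-1}\frac{1-J_l(\varphi_d)^2}{\sin\varphi_d}.
\]
We have $a_{\pm1}=0$ and $a_l>0$ for $|l|\ge2$, as in \cite{BT}. Keeping only the terms with $\sin\varphi_d\ge3/(2|l|)$ gives
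\begin{equation}\label{eq:al}
a_l\ge cv^{-3}\quad(|l|\ge2),\qquad a_l\ge c\quad(|l|\ge\sqrt N-1\ge2).
\end{equation}
For real $l\ge1$ and $\varphi\le\pi/2$ we have $|\partial_lJ_l^2|\le Cl^{-1}\min(l\varphi,1/(l\varphi))$. Summing over $d$ gives $|a_{l+1}-a_l|\le C/(v^3|l|)$.

Identify the plane of the ring with $\C$. On planar $u$, the form $Q'$ couples the mode $l$ only with the mode $2-l$. It satisfies $0\le Q'\le C\|\dot u\|_2^2$, by \eqref{eq:v}. The mode $0$ is a translation. The mode $1$ consists of the rotation and the dilation, and $Q'=3\|\dot u\|_2^2$ on the dilation. On the mode $-1$ we have $Q'=\frac32\|\dot u\|_2^2$. So on the block $\{-1,3\}$,
\[
\|\dot u^{(-1)}\|_2^2\le C\bigl(Q'(u)+\|\dot u^{(3)}\|_2^2\bigr)\le Cv^3Q(u).
\]
The normal modes $0,\pm1$ are rigid motions. Hence $Q\ge cv^{-3}\|\dot u\|_2^2$ orthogonally to the rigid motions, and $Q\ge c\|\dot u\|_2^2$ on the invariant subspace $|l-1|>\sqrt N$. Since $Q(u)=\int\sigma\cdot\dot u$, this gives nondegeneracy and the first two bounds.

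For the last bound write $\sigma$ for $\sigma\cdot\nu$. The hypothesis gives $\hat\sigma(\pm1)=0$. We have $\widehat{\dot z}(l)=\hat\sigma(l)/a_l$ for $|l|\ge2$, and the other modes of $z$ vanish. Multiplication by $\varrho$ acts on coefficients as $N/2\pi$ times the forward difference. So $N|\hat\sigma(l)|/|l|$ is at most a constant times
\[
A_l=\frac1{|l|}\sum_{|l'|\le|l|}|\widehat{\varrho\sigma}(l')| .
\]
It follows that $|\hat z(l)|+|\widehat{\varrho\dot z}(l)|\le C(A_l+|\widehat{\varrho\sigma}(l)|)/a_l$ for $|l|\ge2$. The only other nonzero coefficient is $\widehat{\varrho\dot z}(1)=\widehat{\varrho\sigma}(1)/a_2$. Now use \eqref{eq:al} and Hardy's inequality, separately for $|l|\le\sqrt N$ and $|l|>\sqrt N$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:lin}}

Suppose body $i+d$ exerts a force $n_{d,i}$ on body $i$ and receives the opposite force. The total force then has stress
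\begin{equation}\label{eq:stress}
S_j=\sum_{1\le d\le N/2}\ \sum_{i=j-d+1}^jn_{d,i},
\end{equation}
with the term $d=N/2$ halved. We shall use $|\Delta_dY|\asymp vd$ and
\begin{equation}\label{eq:diff}
\begin{gathered}
\|\Delta_du\|_{\ell^p}\le d\|\Delta_1u\|_{\ell^p},\qquad|\Delta_du_i|\le\sqrt d\,[u],\\
\|(\br i+d)\Delta_dz_i\|_{\ell^2}\le Cd\,[u]_\nu .
\end{gathered}
\end{equation}
The last inequality follows by applying the first to $\br iz_i$.

Write $\nabla S_j=S_j-S_{j-1}$. Then $\cL u=\ddot u-\nabla\Sigma u$, where $\Sigma u$ is the stress of $n_{d,i}=DK(\Delta_dY_i)\Delta_du_i$. Since $\sum_dd^2(vd)^{-3}\le C$, we have for complex $|t|\le1$
\begin{equation}\label{eq:Sig}
\|\Sigma u\|_{\ell^p}\le C\|\Delta_1u\|_{\ell^p},\qquad
\|(\Sigma u)^\sharp\|_{\ell^2}\le C\bigl(\|z\|_{\ell^2}+\|\br j\Delta_1z_j\|_{\ell^2}\bigr).
\end{equation}
If $u$ is supported at $j=0$, then $|(\Sigma u)_j|\le Cv^{-3}\br j^{-2}|u_0|$.

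\emph{The unfolding force.} Solvability requires the vanishing of
\[
\sum_j\int(f_j+\beta r_j)\,dt\qquad\text{and}\qquad\sum_j\int Y_j\times(f_j+\beta r_j)\,dt .
\]
The first gives $b=-\int h$. The $m$-component of the second determines $b'$, with $|b'|\le C(\|h\|_1+\|S^\sharp\|_2)$. The term in $\Lambda$ has torque $\frac12(\Lambda\cdot e)e+(\Lambda\cdot\nu)\nu$, so the other two components determine $\Lambda$. Since $|\Delta_1Y_j\cdot m|\le Cv\br j/N$, we obtain the stated formula for $\Lambda\cdot e$, and
\[
|\Lambda\cdot\nu|\le Cv(\|h\|_1+\|S\|_1),\qquad|\Lambda\cdot e|\le C\tfrac vN(\|h\|_1+\sqrt N\|S^\sharp\|_2).
\]
The term in $\Lambda$ has stress $O(|\Lambda|/R)$, with normal component $O(|\Lambda\cdot e|/R)$. Adding it to $S$ therefore changes the right sides of the two norm bounds by at most a constant factor.

\emph{Reduction to real time.} Along $\Gamma$, with zero data at $t=-\frac12$, solve
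\[
\ddot U=h,\qquad\ddot T=\Sigma u^\circ+S,\qquad u^\circ=\nabla T+U\delta_{j0}.
\]
Then $\cL u^\circ=f$. Let $\psi$ be a cutoff equal to $1$ for $s\le\frac14$ and to $0$ for $s\ge\frac13$. The force $f'=f-\cL(\psi u^\circ)$ is supported in $[\frac14,\frac12]$, and has the same impulse and torque as $f$. By \eqref{eq:Sig} and Gronwall's inequality, it has the form \eqref{eq:f} with
\begin{gather*}
\|h'\|_1\le C\|h\|_1,\qquad\|S'\|_p\le C(\|S\|_p+\|h\|_1),\\
\|S'^\sharp\|_2\le C(\|S^\sharp\|_2+v^{-3}\|h\|_1).
\end{gather*}
The same argument shows that $\psi u^\circ$ obeys the required bounds.

Absorb $\beta r$ into $h'$ and $S'$, and view these as functions on $\R/N\Z$. Then $f'+\beta r=\dot\sigma$, where $\sigma(t)=\int_{t-1}^tS'+\int_{-1/2}^th'$. Let $u'$ be given by Lemma~\ref{lem:four}. To estimate $\dot u'$, use the second bound in \eqref{eq:star}. To estimate its normal component, use the second bound on the contributions of $h'$ and $b'$, which have bounded support, and the first bound on the rest. This gives the required estimates for real $t$.

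On $(-\frac12,\frac14)$ the function $u'$ solves the homogeneous equation. It therefore extends holomorphically to the disc $|t|<\frac14$, and by \eqref{eq:Sig} and Gronwall's inequality it satisfies the same estimates there. Set $\cG f=\psi u^\circ+u'$, translated in the plane of the ring so that $u_0(\frac12)\parallel\nu$. The same continuation identifies the kernel on $\Gamma$ with the kernel in Lemma~\ref{lem:four}. \qed

\subsection{Proof of Proposition \ref{prop:force}}

\emph{The passing body.} For $i\notin E$ we have $k_i=K(vte-\bx_i(0))+o(1)\br{vs}^{-2}$. Hence
\[
\int k_i\,dt=-\frac2v\Bigl(\frac{\bx_i(0)^\perp}{|\bx_i(0)^\perp|^2}+o(1)\Bigr).
\]
On window $a$, write $\chi$ for $\chi(vt')$. There $y_0-x_a-D_a=w_at'+\chi\omega+\eta$, with $|\eta|\le(v^{1/3}+C)t'^2$, and
\[
k_a=K(w_at'+\chi\omega+\eta)-\chi K(w_at'+\omega)+\dot\chi\dot\omega+\tfrac12\ddot\chi\omega .
\]
For real $\xi$ we have $\|DK(\xi)\|=2/|\xi|^3$. So for $|vt'|\le\rho/2$, Lemma~\ref{lem:kep} gives
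\[
|k_a|\le v^{1/3}\min\Bigl(\tfrac49+C\delta+o(1),\ \frac C{v^3|t'|}\Bigr).
\]
This part has $L^1$ norm $o(v^{-2})$. On the rest of $\Gamma$,
\[
k_a=(1-\chi)K(vt'e)+\dot\chi\dot\omega+\tfrac12\ddot\chi\omega+o(1)\br{vs}^{-2}=O(\br{vs}^{-2}\log v).
\]
The first term has integral $O(v^{-2})$, by oddness. The next two have integral $\frac12\int\dot\chi\dot\omega=-p_a(1+o(1))$, by \eqref{eq:om} and parity. Thus $\int k_a\,dt=-\frac2v(\lambda_a'+o(1))$. For all $i$ we also have $\int|t\,k_i|\,ds=o(1/v)$.

The other terms of $g$ are $O(\|\phi\|_\infty^2+v^{-2}\log v)=o(1/v)$. This proves \eqref{eq:kick} and the bounds on $g$.

\emph{The direct force on the ring.} For $j\ne0$, let $f_j^{\rm d}$ be $-\sum_iK(y_j-x_i)$ plus the change in $K(y_0-y_j)$ caused by the $\omega_a$. Then $|f_j^{\rm d}|\le C|vj|^{-2}$. Because $z_j=o(1)$,
\[
f_j^{\rm d}\cdot\nu=\bigl(k\,\mu(\bx)\cdot\nu+o(1)\bigr)|Y_j|^{-3}.
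\]
Summing inwards from $j=\pm N/2$ gives a stress with $|S_j|\le Cv^{-2}\br j^{-1}$ and $|S_j\cdot\nu|\le Cv^{-3}\br j^{-2}$. What is left on body $0$ is $h=-\sum_ik_i+O(v^{-2})$. These satisfy the stated bounds.

We have $Y\cdot m=|Y|^2/2R$ and $\sum_{j\ne0}|Y_j|^{-1}=2v^2(1+o(1))$. So $f^{\rm d}$ contributes $\frac{v^2}R(k\,\mu(\bx)\cdot\nu+o(1))$ to the left side of \eqref{eq:pend}. This is the main term. The direct force on body $0$ contributes $o(v/N)$.

\emph{The nonlinear self-force of the ring.} Its stress is \eqref{eq:stress}, where
\[
|n_{d,i}|\le C(vd)^{-4}|\Delta_du_i|^2,\qquad|n_{d,i}\cdot\nu|\le C(vd)^{-4}|\Delta_du_i|\,|\Delta_dz_i| .
\]
By \eqref{eq:diff} and \eqref{eq:v}, at each time
\begin{align*}
\|S\|_{\ell^2}&\le Cv^{-4}[u]^2,&\|S\|_{\ell^1}&\le Cv^{-1}[u]^2,\\
\|S^\sharp\|_{\ell^2}&\le Cv^{-4}[u][u]_\nu,&\|S^\sharp\|_{\ell^1}&\le Cv^{-1}[u][u]_\nu .
\end{align*}
These are within the stated bounds. After summation by parts, the contribution to \eqref{eq:pend} is at most $C\frac vN\|S^\sharp\|_1=o(v/N)$. \qed

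\subsection{The far side of the ring}\label{sec:far}

It remains to prove the last bound of Theorem~\ref{thm:add}(ii). Let $\Omega=2\pi\nu/N$ and $\eta=\dot u-\Omega\times u$. The equation for $u$ and the bounds above give $\|\dot u\|_2+\|\eta\|_2\le Cv^{-2/3}$ on $\R/N\Z$. Let $\cL_{\tilde y}$ be the linearized operator at $\tilde y$, and $\tilde Q$ its quadratic form. Invariance under time shifts and rotations gives
\[
\cL_{\tilde y}\eta=\dot f^{\rm d}-\Omega\times f^{\rm d}\qquad(|t|>1).
\]
By \eqref{eq:diff}, $|\tilde Q(w)-Q(w)|\le Cv^{-4}\|\dot w\|_2^2$. Hence by \eqref{eq:al},
\[
\tilde Q(w)\ge cv^{-3}\|\dot w\|_2^2-CN^{-2}\|w\|_2^2 .
\]
Let $\psi$ vanish for $|t|\le N/32$ and equal $1$ for $|t|\ge N/16$, with $|\dot\psi|\le C/N$. On its support $|f^{\rm d}|\le CN^{-2}$. Expanding the products, we find
\begin{multline*}
\tilde Q(\psi\eta)+\int\psi^2\eta\cdot\cL_{\tilde y}\eta\\
=\int\dot\psi^2|\eta|^2-\frac12\sum_{d=1}^{N-1}\int(\Delta_d\psi)^2\,\eta(t)\cdot DK(\Delta_d\tilde y)\,\eta(t+d),
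\end{multline*}
and the right side is $O(N^{-2}\|\eta\|_2^2)$. So $X=\|\partial_t(\psi\eta)\|_2$ satisfies
\[
v^{-3}X^2\le CN^{-2}v^{-4/3}+CN^{-3/2}X .
\]
Thus $X\le Cv^{5/6}/N$, and $\ddot u$ has $L^2$ norm $o(v/N)$ on $|t|\ge N/16$.

Finally, pair the terms $d$ and $-d$ in Newton's equation. For $|t|\ge N/8$ this gives
\[
|\ddot u|\le C\sum_{1\le d\le N/2}\Bigl(\frac{|\Delta_du+\Delta_{-d}u|}{(vd)^3}+\frac{vd^2}N\,\frac{|\Delta_{-d}u|}{(vd)^4}\Bigr)+\frac C{N^2}.
\]
The second difference is $d^{3/2}o(v/N)$ for $d\le N/16$, and all differences are $O(\sqrt d)$. Hence $\ddot u=o(v/N)$. \qed

\section{Results}\label{sec:res}

\begin{theorem}\label{thm:main}
Let $\mathcal K$ be a tame knot or link type. There is an $n_0$ such that, for every $n\ge n_0$, the Newtonian problem of $n$ equal masses has a nondegenerate cyclic solution whose trace is a link of type $\mathcal K$. If $\mathcal K$ is a knot, this solution is a simple choreography.
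\end{theorem}

The proof needs a supply of admissible lines, a rule for simplifying the resulting links, and a normal form for $\mathcal K$.

\subsection{Admissible chords}

Consider the solutions given by Theorem~\ref{thm:add} as $N\to\infty$. Call a quantity \emph{moderate} if it is bounded by a fixed power of $v$. For two bodies $A(t)$ and $B(t)$, let $d=(B-A)/|B-A|$ and $\Phi(t)=d\cdot\nu$.

\begin{lemma}\label{lem:chord}
Let $I$ be a fixed compact interval containing no integer. Suppose that on $I$ we have $|\Phi|\le\frac12$, that $A$ and $B$ are moderate, and that the following have moderate inverses: $|A-B|$, $\Phi$, $\ddot\Phi$, $\det(d,\nu,\dot A)$, $\det(d,\nu,\dot B)$, and the distances from the line $AB$ to the other bodies. Suppose $\dot\Phi(t_*)=0$, with $t_*\in I$ bounded away from $\partial I$.

Then for large $N$ and any $E\subset\{A,B\}$ there are an admissible line and time within $O(N^{-1/3})$ of the line $A(t_*)B(t_*)$ and the time $t_*$. Let $\varsigma=\sgn\Phi$, and let $\perp$ refer to this line. Up to angles $O(N^{-1/3})$:
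\begin{itemize}
\item the centre of mass lies in the direction $m^\perp$ from the line;
\item there are vectors $\lambda_A$ and $\lambda_B$ with directions $-\varsigma\nu^\perp$ and $\varsigma\nu^\perp$ respectively. If $P\in E$, then $\lambda_P$ is the multiplier. Otherwise the line passes through $P-\lambda_P/|\lambda_P|^2$.
\end{itemize}
\end{lemma}

\begin{proof}
Parametrize times and lines by $t$ and by the perpendiculars $\xi_A,\xi_B$ from the line to $A$ and $B$, written in an orthonormal normal frame. To first order, the line has direction $d'=d+(\xi_A-\xi_B)/|B-A|$.

By Theorem~\ref{thm:add}(ii), the body $y_j$ contributes to $W$
\[
\log|Y_j|+\log|d'\times(\cos\varphi\,e+\sin\varphi\,m)|,\qquad\varphi=\pi(t+j)/N,
\]
with an error in $C^2$ that is a moderate multiple of $\br j^{-1/2}$. The sum of the first terms has moderate derivatives. The mean of the second term over $\varphi$ is $\log\frac12(1+|d'\cdot\nu|)$. Hence, up to a constant,
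\[
W=\sum_{P\in\{A,B\}\setminus E}\log|\xi_P|+Nw,\qquad w=\log(1+|d'\cdot\nu|)+O(N^{-2/5})\ \text{ in }C^2 .
\]
The critical point equations are $\partial_tw=0$ and $\lambda_P/N=-\partial_{\xi_P}w$. In them $\xi_P=0$ for $P\in E$, and $\xi_P=\lambda_P/|\lambda_P|^2$ otherwise. In the unknowns $t$ and $\lambda_P/N$, they are an $O(N^{-2/5})$ perturbation in $C^1$ of
\[
\frac{\varsigma\dot\Phi}{1+|\Phi|}=0,\qquad\frac{\lambda_B}N=-\frac{\lambda_A}N=\frac{\varsigma\nu^\perp}{(1+|\Phi|)\,|B-A|}.
\]
This system is triangular, and its Jacobian has moderate inverse. So there is a nondegenerate solution with the stated properties. The centre of mass is $Rm+O(\sqrt N)$.
\end{proof}

\subsection{Two topological facts}

Doubling a crossing is surgery along a short half-twisted band between the two strands. This operation commutes with reflections, and with reversing both orientations.

\begin{lemma}\label{lem:band}
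Consider an oriented link with some crossings to be doubled. Suppose a component $C$ bounds a disc that misses the other components and meets the bands only along $C$. The following changes preserve the type of the resulting link.
\begin{enumerate}
\item[(a)] If $C$ carries exactly one band, which joins it to another component, delete $C$ and that band.
\item[(b)] Suppose the disc is flat and $C$ carries exactly two bands, leading to strands that cross its plane in opposite directions. Delete $C$ and the bands, cut the two strands, and join the ends on each side of the plane by an arc parallel to an arc of $C$ between the bands.
\end{enumerate}
\end{lemma}

\begin{proof}
In (a), retract the disc and the band. In (b), shrink the disc to a thin neighbourhood of the chosen arc. After a local isotopy, this arc is straight and the two strands are perpendicular to the plane. The thin disc and the two bands form a single band between the strands. Reflection in the perpendicular bisector of the arc preserves the configuration and reverses all three orientations. It therefore preserves this band. It also changes the sign of the band's twist, so the twist is zero.
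\end{proof}

\begin{proposition}[{Adams et al.\ \cite[Section 2]{Ad}}]\label{prop:petal}
Every tame link has a diagram of the following form. There are $2r$ straight strands through one point, at distinct heights. Their ends have the cyclic order $1^+,\dots,(2r)^+,1^-,\dots,(2r)^-$. The indices are divided into consecutive blocks of even length, one for each component. Disjoint arcs outside the crossing join
\begin{itemize}
\item $(2i-1)^-$ to $(2i)^-$;
\item $(2i)^+$ to $(2i+1)^+$, when these lie in the same block;
\item the first and the last $+$ ends of each block.
\end{itemize}
\end{proposition}

This is the diagram constructed in the proofs of Theorem 2.1 and Corollary 2.2 of \cite{Ad}. For knots it is called a pre-petal projection there.

\subsection{Proof of Theorem \ref{thm:main}}

Fix such a diagram of $\mathcal K$. If $r=1$, then $\mathcal K$ is the unknot and the polygon realizes it. So let $r\ge2$. Solutions can be reflected, so it suffices to obtain $\mathcal K$ or its mirror image. From now on $(x,y,z)$ are Cartesian coordinates, with $x$ pointing right and $z$ pointing up.

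We add rings of $N_0\ll N_1\ll\cdots$ bodies. Finitely many angles are fixed first. Each $N_j$ is then chosen large in terms of all earlier choices. By Theorem~\ref{thm:add}(i), a new ring disturbs the earlier motions as little as we wish. Each ring has a \emph{line}, a half-plane containing it, and a \emph{passage time} modulo $1$. Lines are oriented by increasing $y$ unless we say otherwise. The \emph{resolved link} consists of all the circles, pushed off as in Theorem~\ref{thm:add}(iii), before any crossing is doubled.

\medskip\noindent\emph{Step 1: the triangle and the root.}
Start with the Lagrange triangle, which is nondegenerate by Lemma~\ref{lem:four}. Its bodies are at $\rho_0(\cos\alpha,0,\sin\alpha)$, with $\dot\alpha=\varpi=2\pi/3$. For lines of direction $e$ through the top vertex, $W$ is a constant plus $\frac12\sum_i\log(1-(e\cdot n_i)^2)$, where $n_1,n_2$ are the directions of the two adjacent sides. This has a nondegenerate maximum when $e$ is the $y$ direction, and the multiplier points up. Add the \emph{root} ring along this line, with one exchange and with $m$ pointing down. Put $\epsilon=1/v_0$, where $v_0$ is its speed.

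Every later line will have the form
\[
(x,z)=P+y\,(a,b),\qquad a,b=O(\epsilon).
\]
We call $a$ its \emph{slope}. By Lemma~\ref{lem:chord}, each new $m$ is, up to sign and a negligible error, the normalized projection of the preceding one. By induction,
\begin{equation}\label{eq:tilt}
m\parallel\bigl(O(\epsilon^2),O(\epsilon),1\bigr),\qquad\pm\nu=(1,-a,0)+O(\epsilon^2).
\end{equation}
So each ring lies \emph{up} or \emph{down} from its line, as we choose. We take $\nu$ pointing right, which does not affect $\varsigma\nu$.

\medskip\noindent\emph{Step 2: guided lines.}
All later lines come from Lemma~\ref{lem:chord}. The body $A$, called the \emph{hinge}, belongs to the triangle or to a ring. The body $B$ belongs to a more recent ring, called the \emph{guide}, whose data we mark with a star. We take $B$ at a time $s\ne0$ after its passage by the triangle, with $s$ bounded independently of $N_*$. Its $y$ coordinate is then $y_B\approx\pm v_*s$, with the sign of the guide's orientation.

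Let $D(s)=(A_x,A_z)-P_*-A_y(a_*,b_*)$ be the offset of $A$ from the guide line. By Theorem~\ref{thm:add}(ii), the line $AB$ has
\begin{equation}\label{eq:guided}
P=P_*+D+o(1),\qquad(a,b)=(a_*,b_*)-\frac{D+o(1)}{y_B}.
\end{equation}
This holds with two derivatives, away from the passage times. Up to an additive constant and a factor, $\Phi$ is therefore
\[
\bigl(D_x+O(\epsilon^2)D_z\bigr)/s+o(1).
\]
To leading order its critical points are given by $s\dot D_x=D_x$, and they are nondegenerate when $\ddot D_x\ne0$.

In every use below, $D_x>0$, $D_z\ne0$, and $\dot A$ is nearly vertical. This gives the two determinant conditions of Lemma~\ref{lem:chord}. Since $D_x>0$, formula \eqref{eq:guided} also gives the rule
\begin{equation}\label{eq:rule}
\varsigma=+1\iff a\text{ lies between }a_*\text{ and the slope of the preceding ring.}
\end{equation}
The distance condition is checked in Step 5.

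\medskip\noindent\emph{Step 3: the auxiliary rings.}
These are hinged on the triangle. Suppose the guide is hinged at the angle $\alpha_*$. The critical point equations for a hinge at the angle $\alpha$ are
\[
\varpi s\sin\alpha=\cos\alpha_*-\cos\alpha,\qquad\varpi s\equiv\alpha-\alpha_*\pmod{2\pi/3}.
\]
Taking $|s|$ large gives nondegenerate solutions with $\alpha$ arbitrarily small, of either sign. For these, $a-a_*\approx\pm\rho_0\varpi\sin\alpha/v_*$, with the sign of the guide's orientation. We use the following rings.
\begin{center}
\begin{tabular}{l|c|c|c|c}
ring&guide&sign of $\alpha$&position&exchanges\\\hline
resets&root&$+$&up&$\{A\}$\\
$G_1,\ G_2,\ C_r$&root&$-$&down&$\{A\}$\\
$C_1,\dots,C_{r-1}$&$G_2$&$-$&down&none\\
$F_1,\dots,F_M$&$G_1$&$+$&up&none
\end{tabular}
\end{center}
Here $M$ is $r$ plus the number of blocks, and $G_2$ is oriented by decreasing $y$. After the root, the order of addition is
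\[
G_1,\ \text{reset},\ G_2,\ \text{reset},\ C_1,\dots,C_{r-1},\ \text{reset},\ C_r,\ F_1,\dots,F_M .
\]
Then come $2r$ more resets, each followed by one of the rings of Step 4. The only purpose of a reset is to set the sign $\varsigma$ for the next ring.

Fix all the hinge angles in advance, with each $|\alpha|$ much smaller than the one before. The passage times are then distinct, and
\begin{multline*}
a(G_1)<a(F_M)<\dots<a(F_1)<a(G_2)\\<a(C_{r-1})<\dots<a(C_1)<a(C_r)<0<a(\text{resets}).
\end{multline*}
By \eqref{eq:rule}, $\varsigma=-1$ for the rings guided by the root, and $\varsigma=+1$ for the others. So in the resolved link every auxiliary line passes to the right of its hinge, outside the triangle's circle. It passes to the right of $B$ if its guide is the root, and to the left of $B$ otherwise.

\medskip\noindent\emph{Step 4: the strand rings.}
Each strand of the diagram gives a down ring $L_i$, $1\le i\le2r$, with exchanges at both $A$ and $B$. We add these in the order of the heights of the strands, highest first. Their orientations alternate with the parity of $i$.

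The rings $L_{2i-1}$ and $L_{2i}$ are hinged on $C_i$. The guides are $F_1,\dots,F_M$, assigned in increasing order of index. The rings $L_{2i}$ and $L_{2i+1}$ share a guide when they lie in the same block. No other guides are shared.

Let $C_i$ have $\mathsf N_i$ bodies, radius $\mathsf R_i$ and speed $\mathsf v_i$, and put $\delta_i=a(C_i)-a(G_1)\asymp\epsilon$. Write $\alpha=\pi/2-2\pi t/\mathsf N_i$ for the angle of its point $Y(t)$. By \eqref{eq:tilt} and Theorem~\ref{thm:add}(ii), near $\alpha=0$,
\[
D_x=\mathsf R_i\bigl(\delta_i\cos\alpha+O(\epsilon^2)\bigr),\qquad D_z=-\mathsf R_i\bigl(1-\sin\alpha+O(\epsilon)\bigr),
\]
with two derivatives in $\alpha$. This is where the bound $\ddot u=o(v/N)$ is needed. The critical points are therefore nondegenerate, and satisfy
\[
s\approx\frac{\mathsf N_i}{2\pi}\cot\alpha,\qquad a-a_*\approx-\frac{\delta_i\mathsf v_i\sin\alpha}{v_*}.
\]
As $A$ may be any body of $C_i$, they occur near every small $\alpha>0$. We take $\alpha\approx2\vartheta$ for $L_{2i-1}$ and $\alpha\approx\vartheta$ for $L_{2i}$, where $\vartheta>0$ is small and fixed in advance.

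We must keep the passage times distinct. Reserve in advance $2r$ disjoint arcs of $\R/\Z$, away from the passage times of the root and the auxiliary rings. Compute the critical points with the motion that $C_i$ had when it was added. Replacing $A$ by the next body changes $s$ by about $-1-\tan^2\alpha$. So if $\vartheta$ is small enough, the critical time can be placed in the middle third of the reserved arc. There the later rings cause only a $C^2$ small disturbance, and the critical point persists.

The preceding ring is a reset, so $\varsigma=-1$. In the resolved link, a strand line thus passes to the right of its hinge, outside the disc of $C_i$, and to the left of $B$.

\medskip\noindent\emph{Step 5: relative positions.}
Say that one line passes \emph{above} another if it is the higher one where they cross in the top view. Writing $\Delta$ for differences, this means
\[
\Delta P_z-\Delta P_x\,\Delta b/\Delta a>0 .
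\]
By \eqref{eq:guided}, $\Delta b/\Delta a$ is bounded independently of $\epsilon$, with two exceptions. These are a strand line with its guide, and two strand lines with a common guide. There it is $O(1/\epsilon)$. By \eqref{eq:tilt}, the sections $y=\text{const}$ of the half-planes are vertical up to $O(\epsilon^2)$. So if $\ell'$ passes above $\ell$, an up half-plane on $\ell'$ is disjoint from a down half-plane on $\ell$.

\smallskip
(a) \emph{An auxiliary line passes above the root, above earlier auxiliary lines with down rings, and below earlier auxiliary lines with up rings.}

If the earlier line is its guide, this follows from the sides found in Step 3. Indeed, $D_z<0$ when the guide is the root, and $D_z>0$ when it is $G_1$ or $G_2$. A line guided by $G_j$ is parallel to $G_j$ up to $o(\epsilon)$. Its hinge lies above the chord joining the hinges of the root and of $G_j$, so it passes above the root.

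In the remaining cases, let $\alpha$ be the earlier hinge angle. Then $\Delta P\approx\rho_0(\alpha^2/2,-\alpha)$. The ratio $|\Delta b/\Delta a|$ is about $2/|\alpha(G_j)|$ if both lines are guided by $G_j$, and about $1$ otherwise. It is much smaller than $1/|\alpha|$, so the sign of $\Delta P_z$ decides.

\smallskip
(b) \emph{A strand line hinged on $C_i$ passes below all auxiliary lines. It misses the discs of the root, $G_1$, $G_2$ and $C_1,\dots,C_i$. It meets the disc of each later $C_{i'}$ at one interior point, with $0<y<2\mathsf R_i$.}

It passes below its guide by Step 4, since $D_z<0$. The rest follows from $P\approx\mathsf R_i(\delta_i\cos\alpha,\ \sin\alpha-1)$ and $\delta_{i'}\ge\delta_i-o(\epsilon)$. In particular the line stays at distance at least $\mathsf R_i/2$ from the origin.

\smallskip
(c) \emph{The slopes of $L_1,\dots,L_{2r}$ decrease, and their intercepts $P$ move to the right and downwards. Two of these lines with different guides cross in the top view between their hinges and their guide points, and the one with larger index is below. Two with a common guide are skew, and cross beyond both guide points.}

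The monotonicity follows from Steps 3 and 4 and from $\mathsf v_{i+1}\gg\mathsf v_i$. For different guides, let $C_i$ be the larger of the hinge rings. Then $\Delta P_x\asymp\epsilon\mathsf R_i$, $\Delta P_z\asymp-\mathsf R_i$ and $\Delta a\asymp-1/v(G_1)$. The crossing is at $y\asymp\epsilon\mathsf R_iv(G_1)$. This is much larger than $\mathsf R_i$ and much smaller than $v(F_1)$.

For a common guide, the offsets of $L_{2i}$ and $L_{2i+1}$ from it are $D(1-y/y_B)$ and $D'(1-y/y_B')$, up to negligible errors. Here $y_B\ll y_B'$ and $D_x/y_B\ll D_x'/y_B'$, so the crossing has $y>y_B'$. The vectors $D$ and $D'$ are not parallel, because $\cos\alpha/(1-\sin\alpha)$ is increasing. So the lines are skew.

\smallskip
These statements hold with a margin. The distance from the point $Y(t)$ of a ring to a later line is at least $c\br t$, or at least $c|t-t_*|$ if that line is hinged or guided at $Y(t_*)$. Here $c$ does not depend on the size of that ring or of later ones. By Theorem~\ref{thm:add}(ii), the deformations $u$ are negligible against these distances.

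This verifies the remaining hypotheses of Lemma~\ref{lem:chord} and of Theorem~\ref{thm:add}(iii) at each stage. When $G_1$ is added, the quantities in the lemma are bounded by powers of $v_0$. At every later stage they are bounded independently of the size of the preceding ring. The margin also lets us shrink the deformations to zero, moving each line with its hinge and guide point. So we may treat all components of the resolved link as round circles.

\medskip\noindent\emph{Step 6: removing the auxiliary rings.}
By (a) and (b), the flat disc of an auxiliary ring can meet only two kinds of curves. These are earlier rings on the same side (up or down) and, in the case of $C_{i'}$, the strand lines hinged on earlier $C_i$. The disc misses the triangle's circle, because it extends from the hinge away from the equator $z=0$. We now apply Lemma~\ref{lem:band} repeatedly.

First remove the up rings, oldest first. Each reset, and each $F_j$ that guides one line, is simply deleted. A shared guide is crossed in opposite directions by $L_{2i}$ and $L_{2i+1}$. Removing it cuts these two lines, joins their parts with smaller $y$, and joins their parts with larger $y$. The new arcs run along the segment between the two guide points, which meets no other disc.

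Next delete the root. Its line passes above the triangle's circle, and its disc can be bent around the left side of that circle, where there are no other curves. Then delete $G_1$ and $G_2$. The triangle's circle now carries only the band to $C_r$, and we delete it too.

Finally remove $C_1,\dots,C_r$ in turn. The plane of $C_i$ is crossed in opposite directions by $L_{2i-1}$ and $L_{2i}$, so these two lines are cut and joined in the same way. The strip between them over $0\le y\le2\mathsf R_i$ lies at depth about $\mathsf R_i$ and meets no other curve. Slide the two new arcs to the two ends of this strip. By (b), the two lines then miss the discs of the later $C_{i'}$, and the induction continues.

\medskip\noindent\emph{Step 7: the link type.}
Only the strand rings remain, cut and joined along their lines. Choose $y_*$ beyond all the crossings in (c), but much smaller than the radius of any strand ring. Look from above at the tangle formed by the lines in $|y|\le y_*$. Call the ends of $L_i$ at $y=\pm y_*$ the points $i^\pm$. The tangle consists of
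\begin{itemize}
\item caps from $(2i-1)^-$ to $(2i)^-$;
\item caps from $(2i)^+$ to $(2i+1)^+$ within each block, each with one removable curl;
\item for each block, a zigzag that joins its first and last $+$ ends and visits its lines in increasing order.
\end{itemize}
By (c), all other crossings lie on the zigzags, and at each of them the larger index is below. The zigzags thus form a descending diagram. They can be isotoped to disjoint arcs without crossings.

Outside this tangle, $L_i$ is one arc from $i^+$ to $i^-$, lying in a half-plane below its line. We can turn the half-planes to be exactly vertical. By Step 5, their tilts $O(\epsilon^2)$ are too small for this to cross another line. The radii are widely separated, so the lower parts of the arcs form one multiple crossing, with heights in the order in which the rings were added. The slopes are monotone, so the ends have the cyclic order of Proposition~\ref{prop:petal}. Moving the crossingless tangle to the outside of the multiple crossing gives the chosen diagram of $\mathcal K$, up to reflection.

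The solution is nondegenerate and has $n=3+\sum_jN_j$ bodies. The last $N_j$ may be any sufficiently large integer, so every large $n$ occurs. If $\mathcal K$ is a knot, the trace is a single curve and the solution is a simple choreography. \qed

\end{document}
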